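\documentclass[10pt, leqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\FL{\mathbf{F}}
\def\EE{\mathbf{E}}
\def\HH{\mathbf{H}}
\def\JJ{\mathbf{J}}
\def\UU{\mathbf{U}}
\def\X{\mathbf{X}}
\def\Y{\mathbf{Y}}
\def\0{\mathbf{0}}
\def\aa{\mathfrak{a}}
\def\g{\mathfrak{g}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\q{\mathfrak{q}}
\def\La{\mathfrak{L}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
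\DeclareMathOperator{\tr}{tr}

\title{The linearity problem for compact $R$-analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a pro-$p$ domain. If $R$ has characteristic zero, we show that every compact $R$-analytic group is a closed subgroup of some $\GL_n(R)$. If $R$ has positive characteristic, we construct an $R$-perfect group that is not linear over any commutative ring.
\end{abstract}

\maketitle

\section{Introduction}

A basic fact in Lazard's theory \cite{La65} is that compact $p$-adic analytic groups are closed subgroups of the groups $\GL_n(\Z_p)$. Analytic groups can be defined, more generally, over any \emph{pro-$p$ domain} $R$, that is, over an infinite complete Noetherian local domain with finite residue field of characteristic $p$, see \cite[Chapter 13]{DDMS}. The main examples are $\Z_p[[t_1,\dots,t_m]]$ and $\F_p[[t_1,\dots,t_m]]$. Locally, an $R$-analytic group is given by a formal group law over $R$. The groups defined by such laws are called $R$-standard, and among them are the $R$-perfect groups of Lubotzky and Shalev \cite{LS94}, which are topologically finitely generated. Both notions are recalled in Subsection \ref{standard}.

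The question of whether linearity survives in this generality goes back to \cite[Question 2, p.~311]{LS94}. It has a weak and a strong form. A group is \emph{linear over} a commutative ring $Q$ if it embeds abstractly in some $\GL_n(Q)$, whereas a profinite group is \emph{$R$-linear} if it is topologically isomorphic to a closed subgroup of some $\GL_n(R)$. The conjecture, as recorded in \cite{Ja06}, is that $R$-analytic pro-$p$ groups are $R$-linear.

Linearity was obtained for just-infinite $R$-analytic groups by Jaikin-Zapirain \cite{Ja02}, and for $\Z_p[[t]]$-perfect groups by Camina and du Sautoy \cite{CD}. In characteristic zero there are two general results. Jaikin-Zapirain \cite{Ja06} showed that \emph{finitely generated} $R$-standard groups are $R$-linear. Casals-Ruiz and Zozaya \cite{CZ} dealt with all compact $R$-analytic groups, but their representations are abstract and have coefficients in an ultrapower of $\Z_p$. For positive characteristic, they ask whether the $\F_p[[t]]$-standard groups of a given dimension are linear over fields with bounded degree \cite[Subsection 2.3]{CZ}.

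Here we settle both forms of the problem for every pro-$p$ domain. In characteristic zero the strong form holds without further hypotheses, and the single ring $\Z_p[[t]]$ serves for all $R$ at once.

\begin{theorem}\label{main0}
Let $R$ be a pro-$p$ domain of characteristic zero and let $G$ be a compact $R$-analytic group. For some $n$, the group $G$ is topologically isomorphic to a closed subgroup of $\GL_n(R)$, and also to a closed subgroup of $\GL_n(\Z_p[[t]])$. If $G$ is $R$-standard of dimension $d$, then $n$ can be chosen depending only on $R$ and $d$.
\end{theorem}

In positive characteristic even the weak form fails.

\begin{theorem}\label{mainp}
Let $R$ be a pro-$p$ domain of characteristic $p$.
\begin{itemize}
\item[(i)] There is an $R$-perfect group that is not linear over any commutative ring.
\item[(ii)] There is an $R$-standard group of dimension $2$ that is not linear over any field, nor over any commutative Noetherian ring.
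\item[(iii)] Every compact $R$-analytic group of dimension $1$ is $R$-linear.
\end{itemize}
\end{theorem}

Thus the question in \cite{CZ} has a negative answer, the theorems of \cite{CD} and \cite{Ja06} have no analogue in characteristic $p$, and $2$ is the least dimension of a counterexample. Both of our examples are central extensions of $R$-linear groups. This is to be expected, because an $R$-standard group is linear modulo its centre \cite[Proposition 5.1]{Ja02}.

The proof of Theorem \ref{main0} follows the strategy of \cite{Ja06}: one changes the ring so that a power of the maximal ideal becomes divisible by $p$, and then exponentiates a representation of the Lie algebra. In \cite{Ja06}, finite generation forces the soluble radical to be nilpotent, and an integral representation is then supplied by work of Weigel \cite{Wei}. We use instead a version of Ado's Theorem with bounded denominators that holds for all Lie lattices (Lemma \ref{ado}), together with a change of rings that preserves the bounds (Lemma \ref{change}). For Theorem \ref{mainp}, we bound the size of certain triangular patterns of commutator relations in linear groups (Lemma \ref{ladder}). We then violate the bound with lacunary series of additive polynomials of the type introduced by Carlitz \cite{Car}.

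\section{Proof of Theorem \ref{main0}}

\subsection{Notation and conventions}\label{notation}

Rings have an identity, $[x,y]=x^{-1}y^{-1}xy$ in a group, and $v_p$ is the $p$-adic valuation. The letter $R$ always denotes a pro-$p$ domain, $\m$ its maximal ideal and $K$ its field of fractions. Following \cite{CZ}, the $N$-th power of an ideal $\aa$ is written $\aa^{*N}$, and $\aa^d$ is a Cartesian power. Boldface letters stand for tuples.

A non-zero series $f\in R[[X]]$ has finitely many zeros in $\m$. Indeed, distinct zeros $a$ give distinct height one primes $(X-a)$ containing $f$, and the Noetherian domain $R[[X]]$ has only finitely many such primes. Since $\m^{*N}$ is infinite, induction on $d$ shows that a non-zero element of $R[[X_1,\dots,X_d]]$ cannot vanish on all of $(\m^{*N})^d$.

\subsection{Reduction to \texorpdfstring{$R$}{R}-standard groups}\label{standard}

An \emph{$R$-standard group} of dimension $d$ and level $N$ is a group on the space $(\m^{*N})^d$, with identity $\0$, whose product is given by a tuple $\FL\in R[[\X,\Y]]^d$. By the previous paragraph, $\FL$ is a formal group law. So it defines a group $\FL(\aa)$ on $\aa^d$ for every ideal $\aa\subseteq\m$. These are pro-$p$ groups, and reduction modulo $\m^{*M}$ shows that $\FL(\m^{*M})$ is an open normal subgroup of $\FL(\m)$ of index $|\m:\m^{*M}|^d$. The group $G=\FL(\m)$ is \emph{$R$-perfect} if $[G,G]=\FL(\m^{*2})$. The \emph{Lie algebra} of $\FL$ is $R^d$ with the bracket $\mathbf{B}(x,y)-\mathbf{B}(y,x)$, where $\mathbf{B}$ is the quadratic part of $\FL$.

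As in \cite{CZ}, all that we need about a general compact $R$-analytic group is that it has an open $R$-standard subgroup of the same dimension \cite[Theorem 13.20]{DDMS}. A faithful continuous representation of degree $n$ of an open subgroup of index $k$ induces one of degree $kn$ of the whole group. By compactness, the latter is a topological isomorphism onto a closed subgroup. It is therefore enough to prove Theorem \ref{main0} for the groups $\FL(\m)$.

For the rest of this section $R$ has characteristic zero. By Cohen's Structure Theorem \cite{Cohen}, we may fix a subring $P=\Z_p[[t_1,\dots,t_m]]$, with $m\geq 0$, over which $R$ is a finitely generated module. We put $r=[K:\Frac P]$.

\subsection{Ado's Theorem with bounded denominators}

By Ado's Theorem, a Lie algebra of dimension $d$ over a field of characteristic zero has a faithful finite-dimensional representation. Its degree can be bounded in terms of $d$ alone. Indeed, having a faithful representation of a given degree is a first-order condition on the structure constants, so otherwise an ultraproduct would contradict the theorem.

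\begin{lemma}\label{ado}
For each $d$ there are positive integers $\ell_d$ and $c$ with the following property. If $\La$ is a Lie $R$-algebra that is free of rank $d$, then there is a faithful representation $\phi\colon K\otimes_R\La\to\Mat_\ell(K)$, with $\ell\leq\ell_d$, such that the associative $R$-algebra generated by $c\,\phi(\La)$ is a finitely generated $R$-module.
\end{lemma}

\begin{proof}
Let $\g=K\otimes_R\La$, and let $\phi_0\colon\g\to\Mat_n(K)$ be faithful, with $n$ depending only on $d$. Put $c=n!$. Over an algebraic closure $\overline K$, write $\overline{K}^{n}=V_1\oplus\dots\oplus V_k$ as a sum of indecomposable modules, and define
$$\psi_j(x)=\phi_0(x)|_{V_j}-\frac{\tr(\phi_0(x)|_{V_j})}{\dim V_j}\,\mathrm{id}_{V_j}\qquad(x\in\g,\ 1\leq j\leq k).$$
The traces vanish on $[\g,\g]$. Hence each $\psi_j$ is a representation, and their sum agrees with $\phi_0$ on $[\g,\g]$. Let $\psi_0$ be a representation of degree $d+1$ with kernel $[\g,\g]$, by strictly upper triangular matrices supported on the first row. Then
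$$\psi=\psi_0\oplus\psi_1\oplus\dots\oplus\psi_k\colon\g\to\Mat_{n+d+1}(\overline K)$$
is injective.

Fix $x\in\La$, and let $\Lambda$ be the additive subgroup of $\overline K$ generated by the eigenvalues of $\ad x$. As $\ad x$ preserves $\La$, the elements of $\Lambda$ are integral over $R$. Let $j\geq1$. The generalised $\alpha$-eigenspace of $\ad x$ in $\overline K\otimes_K\g$ maps the generalised $\mu$-eigenspace of $\psi_j(x)$ into the generalised $(\mu+\alpha)$-eigenspace. So grouping the generalised eigenspaces of $\psi_j(x)$ by cosets of $\Lambda$ decomposes $V_j$ into submodules. Since $V_j$ is indecomposable, all the eigenvalues $\mu$ of $\psi_j(x)$ lie in one coset. Since $\tr\psi_j(x)=0$, they satisfy $(\dim V_j)\mu\in\Lambda$. Consequently the eigenvalues of $c\,\psi(x)$ are integral over $R$, and $c\,\psi(x)$ is annihilated by a monic polynomial over $R$.

These eigenvalues also lie in the splitting field of the characteristic polynomial of $\phi_0(x)$, which has degree at most $n!$ over $K$. Hence $c\,\psi(x)$ is annihilated by a monic polynomial over $K$ of degree at most $b=(n+d+1)\,n!$.

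Now let $x_1,\dots,x_d$ be a basis of $\La$, let $y_i=c\,\psi(x_i)$, and let $\Omega$ be the $R$-algebra generated by the $y_i$. As $y_iy_j-y_jy_i\in Ry_1+\dots+Ry_d$, the ordered monomials $y_1^{a_1}\cdots y_d^{a_d}$ span $\Omega$. By the two preceding paragraphs, $\Omega$ is a finitely generated $R$-module and $\dim_K K\Omega\leq b^d$. Take $\ell_d=b^d$, and let $\phi(x)$ be left multiplication by $\psi(x)$ on $K\Omega$.
\end{proof}

\subsection{Change of rings}

The next lemma amounts to restricting the elements of $R$ to a small polydisc around a sufficiently general point. Compare with \cite[Section 2]{Ja06}.

\begin{lemma}\label{change}
Let $\Omega\subseteq\Mat_\ell(K)$ be an $R$-subalgebra that is finitely generated as an $R$-module. There exist an extension $L/\Q_p$ of degree at most $r$, with ring of integers $\OO$ and uniformiser $\pi$, an injective ring homomorphism
$$\sigma\colon R\to A=\OO[[s_1,\dots,s_m]],$$
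and a matrix $g\in\GL_\ell(L)$, such that $\sigma(\m)\subseteq\pi A$ and $g\,\sigma(\Omega)\,g^{-1}\subseteq\Mat_\ell(A)$. Here $\sigma$ is extended to $K$ and applied entrywise.
\end{lemma}

\begin{proof}
Every element of $K$ has a denominator in $P$. So there are $\theta\in R$ with $K=(\Frac P)(\theta)$ and $0\neq\delta\in P$ with $\delta\Omega\subseteq\Mat_\ell(R)$. As $P$ is integrally closed, the minimal polynomial $h$ of $\theta$ lies in $P[Y]$. By Subsection \ref{notation}, the product of $\delta$ and the discriminant of $h$ is non-zero at some point $a\in(p\Z_p)^m$. After replacing $t_i$ by $t_i-a_i$, we may assume that $a=\0$.

Let $h_0\in\Z_p[Y]$ be obtained from $h$ by setting all $t_i=0$. Let $y_0$ be a root of $h_0$ and put $L=\Q_p(y_0)$. Then $y_0\in\OO$ and $b=h_0'(y_0)\neq0$. Choose $k$ with $p^k\in p\,b^2\delta(\0)\OO$, and consider the injective substitution homomorphism
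$$\sigma_0\colon P\to A,\qquad t_i\mapsto p^ks_i.$$
The image $\tilde h\in A[Y]$ of $h$ satisfies $\tilde h(y_0)\in p\,b^2A$ and $\tilde h'(y_0)\in b(1+pA)$. Thus $\tilde h(y_0)\in\tilde h'(y_0)^2pA$. Since $A$ is $p$-adically complete, Hensel's Lemma \cite[Theorem 7.3]{Eis} gives a root of $\tilde h$ in $A$. Sending $\theta$ to this root extends $\sigma_0$ to a field embedding $K\to\Frac A$.

Since $R$ is integral over $P$ and $A$ is integrally closed, $\sigma_0(R)\subseteq A$. Each element of $\m$ has a power in the ideal $(p,t_1,\dots,t_m)R$, whose image lies in the prime ideal $\pi A$. Hence $\sigma_0(\m)\subseteq\pi A$.

Moreover $\sigma_0(\delta)\in\delta(\0)(1+pA)$, so $\sigma_0(\Omega)\subseteq\delta(\0)^{-1}\Mat_\ell(A)$. The constant terms of the elements of $\sigma_0(\Omega)$ therefore form a ring $\Omega_0\subseteq\delta(\0)^{-1}\Mat_\ell(\OO)$. The $\OO$-span of $\Omega_0\OO^\ell$ is an $\Omega_0$-invariant lattice in $L^\ell$, so $g\Omega_0g^{-1}\subseteq\Mat_\ell(\OO)$ for some $g\in\GL_\ell(L)$. For some $k'\geq0$, all the elements of $g\sigma_0(\Omega)g^{-1}$ lie in $p^{-k'}\Mat_\ell(A)$, and their constant terms are integral. The composition $\sigma$ of $\sigma_0$ with the substitution $s_i\mapsto p^{k'}s_i$ has the required properties.
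\end{proof}

The number of variables can then be reduced to one.

\begin{lemma}\label{onevariable}
There is a continuous injective ring homomorphism $P\to\Z_p[[t]]$.
\end{lemma}

\begin{proof}
As $\F_p[[t]]$ is uncountable, there are $u_1,\dots,u_m\in\Z_p[[t]]$ whose reductions modulo $p$ are algebraically independent over $\F_p$. Consider the substitution $t_i\mapsto pu_i$. Given $0\neq f=\sum_\alpha a_\alpha t_1^{\alpha_1}\cdots t_m^{\alpha_m}$, let $v$ be the minimum of the numbers $v_p(a_\alpha)+\alpha_1+\dots+\alpha_m$. It is attained by finitely many $\alpha$. So, modulo $p$, the element $p^{-v}f(pu_1,\dots,pu_m)$ is the value of a non-zero polynomial over $\F_p$ at the reductions of the $u_i$, and it does not vanish.
\end{proof}

\subsection{Exponentiation}

The following is a form of the usual Lie correspondence (cf.\ \cite[Section 4]{Ja06}). We give a proof in order to keep track of the denominator $c$.

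\begin{lemma}\label{exp}
Let $A=\OO[[s_1,\dots,s_m]]$ be as above, with maximal ideal $\n$. Let $\FL$ be a formal group law over $A$ with Lie algebra $\La=A^d$. Suppose that $\phi\colon\La\to\Mat_\ell(A[1/p])$ is an injective homomorphism of Lie $A$-algebras with $c\,\phi(\La)\subseteq\Mat_\ell(A)$ for a positive integer $c$, and put $q=p^2c$. Then there is a continuous monomorphism $\FL(q\n)\to\GL_\ell(A)$.
\end{lemma}

\begin{proof}
Let $\HH$ be the formal group law over $\Frac A$ given by the Baker--Campbell--Hausdorff series of $\La$. Over a field of characteristic zero, formal group laws and finite-dimensional Lie algebras form equivalent categories \cite[Part II, Chapter V]{Serre}. So there is an isomorphism $\EE$ from $\HH$ to $\FL$ over $\Frac A$ whose linear part is the identity. In particular,
$$\EE((\tau+\tau')\UU)=\FL(\EE(\tau\UU),\EE(\tau'\UU))$$
for scalar variables $\tau$ and $\tau'$. Differentiating at $\tau'=0$ gives $\frac{d}{d\tau}f(\EE(\tau\UU))=(Df)(\EE(\tau\UU))$ for all $f\in A[\UU][[\X]]$, where
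$$D=\sum_{i,j}U_i\,\frac{\partial F_j}{\partial Y_i}(\X,\0)\,\frac{\partial}{\partial X_j}.$$
By Taylor's formula, the part of degree $n$ of the $j$-th component of $\EE$ is $\frac1{n!}(D^nX_j)|_{\X=\0}$, which has coefficients in $\frac1{n!}A$. As $v_p(n!)\leq n-1$, the tuple $q^{-1}\EE(q\UU)$ has coefficients in $A$. Its linear part is the identity, so it has a compositional inverse $\JJ\in A[[\X]]^d$, and $q\JJ(\X)=\EE^{-1}(q\X)$.

The matrix $q\,\phi(\JJ(\X))$ lies in $p^2\Mat_\ell(A[[\X]])$ and has no constant term. Hence
$$\rho(\X)=\exp\big(q\,\phi(\JJ(\X))\big)\in\GL_\ell(A[[\X]]).$$
Put $\FL_q=q^{-1}\FL(q\X,q\Y)\in A[[\X,\Y]]^d$. Then $q\JJ(\FL_q)=\HH(q\JJ(\X),q\JJ(\Y))$, and the Baker--Campbell--Hausdorff formula gives $\rho(\FL_q)=\rho(\X)\rho(\Y)$. This is an identity of power series over $A$, so it may be evaluated on $\n^d\times\n^d$. Thus $qx\mapsto\rho(x)$ is a continuous homomorphism $\FL(q\n)\to\GL_\ell(A)$.

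Suppose that $\rho(x)=I$, and let $Z=q\,\phi(\JJ(x))\in p^2\Mat_\ell(A)$. Then
$$0=\exp(Z)-I=Z\Big(I+\sum_{n\geq2}Z^{n-1}/n!\Big),$$
and the last factor is congruent to $I$ modulo $p$. So $Z=0$, whence $\JJ(x)=\0$ and $x=\0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main0}]
By Subsection \ref{standard}, we may assume that $G=\FL(\m)$ for a formal group law $\FL$ of dimension $d$. Let $\La$ be its Lie algebra, with standard basis $x_1,\dots,x_d$. Take $c$ and $\phi$ as in Lemma \ref{ado}. Apply Lemma \ref{change} to the $R$-algebra generated by $c\,\phi(\La)$, obtaining $\sigma\colon R\to A$ and $g$. Note that $\sigma$ is continuous, because $\sigma(\m)\subseteq\pi A$.

Applying $\sigma$ to the coefficients of $\FL$ gives a formal group law $\FL^\sigma$ over $A$ with Lie algebra $A\otimes_R\La$. The matrices $g\,\sigma(\phi(x_i))\,g^{-1}\in c^{-1}\Mat_\ell(A)$ define a representation of this Lie algebra. It is faithful, since linear independence is preserved by field extensions. By Lemma \ref{exp}, the group $\FL^\sigma(q\n)$ embeds continuously in $\GL_\ell(A)$, where $q=p^2c$.

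Let $M=r\,v_p(q)+1$. As $[L:\Q_p]\leq r$, we have $\sigma(\m^{*M})\subseteq\pi^MA\subseteq q\n$. So applying $\sigma$ coordinatewise embeds $\FL(\m^{*M})$ in $\FL^\sigma(q\n)$. Furthermore, $A$ is free of rank at most $r$ over $\Z_p[[s_1,\dots,s_m]]\cong P$. We obtain continuous monomorphisms
$$\FL(\m^{*M})\hookrightarrow\FL^\sigma(q\n)\hookrightarrow\GL_\ell(A)\hookrightarrow\GL_{r\ell_d}(P).$$
The induced representation embeds $G$ continuously in $\GL_n(P)$, where
$$n=r\,\ell_d\,|\m:\m^{*M}|^d$$
depends only on $R$ and $d$. Finally, $P$ embeds continuously in $R$ by construction, and in $\Z_p[[t]]$ by Lemma \ref{onevariable}.
\end{proof}

\section{Proof of Theorem \ref{mainp}}

From now on $R$ has characteristic $p$, and $t$ is a fixed non-zero element of $\m$. A non-zero power series in $t$ over $\F_p$ is a power of $t$ times a unit, so we may regard $\F_p[[t]]$ as a closed subring of $R$.

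\subsection{An obstruction to linearity}

\begin{definition*}
Let $h,k\geq1$. A \emph{ladder} of height $h$ and width $k$ in a group is a family of elements $x_{a,i}$ and $y_{b,i}$, with $1\leq a,b\leq h$ and $1\leq i\leq k$, such that
$$w(a,b)=[x_{a,1},y_{b,1}]\cdots[x_{a,k},y_{b,k}]$$
is trivial when $a+b\leq h$ and non-trivial when $a+b=h+1$.
\end{definition*}

Ladders in linear groups are controlled by the triangular criterion for linear independence, a familiar tool in combinatorics (see \cite{BF}).

\begin{lemma}\label{ladder}
Let $\Gamma$ be linear over a commutative Noetherian ring. Then there is a constant $\kappa\geq 1$ such that every ladder in $\Gamma$ of width $k$ has height at most $\kappa^k$.
\end{lemma}

\begin{proof}
Let $\Gamma\leq\GL_n(Q)$ with $Q$ Noetherian, and let $0=\bigcap_i\q_i$ be a primary decomposition in $Q$. Each $Q/\q_i$ embeds in its localisation at its nilradical, which is Artinian. So we may assume that $Q$ is Artinian, say of length $\lambda$.

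Given a ladder of height $h$ and width $k$, consider the free $Q$-module $V=\Mat_n(Q)^{\otimes 2k}\oplus Q$ and its elements
$$v_a=\big(x_{a,1}^{-1}\otimes x_{a,1}\otimes\dots\otimes x_{a,k}^{-1}\otimes x_{a,k},\ 1\big).$$
For each $b$, the $Q$-linear map $T_b\colon V\to\Mat_n(Q)$ defined by
$$T_b(Z_1\otimes Z_1'\otimes\dots\otimes Z_k\otimes Z_k',\ z)=\prod_{i=1}^k\big(Z_i\,y_{b,i}^{-1}\,Z_i'\,y_{b,i}\big)-zI$$
satisfies $T_b(v_a)=w(a,b)-I$. So $T_{h+1-a}$ vanishes on $v_1,\dots,v_{a-1}$ but not on $v_a$. The submodules $Qv_1+\dots+Qv_a$, for $0\leq a\leq h$, thus form a strictly increasing chain. Hence $h\leq\lambda(n^{4k}+1)\leq(2\lambda n^4)^k$.
\end{proof}

\subsection{Additive polynomials}

For $n\geq1$, let $V_n$ be the $\F_p$-span of $t,t^2,\dots,t^{n-1}$, so that $V_1=0$, and put
$$e_n(X)=\prod_{v\in V_n}(X-v).$$
We have $e_1=X$ and, inductively, $e_{n+1}=e_n^p-e_n(t^n)^{p-1}e_n$. So $e_n$ is an $\F_p[t]$-linear combination of $X,X^p,\dots,X^{p^{n-1}}$, and in particular it is additive. By definition,
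\begin{equation}\label{triangular}
e_n(t^a)=0\ \text{ for } 1\leq a<n,\qquad\text{and}\qquad e_n(t^n)\neq0.
\end{equation}
Moreover, $e_n$ is a product of $p^{n-1}$ elements of the maximal ideal of $R[[X]]$, so $e_n\to0$ in this complete local ring. This ensures the convergence of the series used below.

Define odd integers $N_j$ by $N_1=3$ and $N_{j+1}=3^{5^{N_j}}$. All we need about their growth is that, for every constant $\kappa\geq1$,
\begin{equation}\label{growth}
N_{j+1}-4p^{N_j}-1>\kappa^{4^{N_j}}\qquad\text{for all large } j.
\end{equation}

\subsection{A perfect group}\label{perfect}

Let $H$ be the group of block matrices
$$\begin{pmatrix}1&u&z\\0&g&v\\0&0&1\end{pmatrix}\in\SL_5(R),\qquad g\in\SL_3(R),$$
that are congruent to $I$ modulo $\m$. We use coordinates $(x,z)\in\m^{14}\times\m$, where $x$ lists the entries of $u$, $v$ and $g-I$, except for the last diagonal entry of $g-I$. The equation $\det g=1$ expresses the omitted entry as a power series in the others. So $H$ is $R$-standard, with a law of the form
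$$(x,z)(y,w)=\big(\Phi(x,y),\ z+w+\gamma(x,y)\big),$$
where $\gamma(x,y)$ is the product of the row $u$ of $x$ and the column $v$ of $y$.

Consider the additive power series
$$f(X)=\sum_{j\geq1}e_{N_j}(X)\in R[[X]],$$
and let $G$ be the space $\m^{14}\times\m^{14}\times\m$ with the product
$$(x,x',z)(y,y',w)=\big(\Phi(x,y),\ \Phi(x',y'),\ z+w+\gamma(x,y)+f(\gamma(x',y'))\big).$$
Since $f$ is additive, the surjection
$$H\times H\to G,\qquad\big((x,z),(x',z')\big)\mapsto(x,x',z+f(z'))$$
preserves products. Therefore $G$ is a group, and it is $R$-standard of dimension $29$ and level $1$. Restricting to the two factors gives continuous homomorphisms $\iota_1,\iota_2\colon H\to G$, namely
$$\iota_1(x,z)=(x,\0,z)\qquad\text{and}\qquad\iota_2(x,z)=(\0,x,f(z)).$$

Write $\varepsilon_{ij}$ for the matrix units and $E_{ij}(a)=I+a\varepsilon_{ij}$. Let $\Delta$ be the set of pairs $(i,j)$ with $1\leq i\leq4$, $2\leq j\leq5$ and $i\neq j$. Then $E_{ij}(a)\in H$ for $(i,j)\in\Delta$ and $a\in\m$. For each $(i,j)\in\Delta$ there is some $k\in\{2,3,4\}\setminus\{i,j\}$. For any such $k$, the pairs $(i,k)$ and $(k,j)$ lie in $\Delta$, and
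\begin{equation}\label{steinberg}
[E_{ik}(a),E_{kj}(b)]=E_{ij}(ab).
\end{equation}

\begin{lemma}\label{isperfect}
The group $G$ is topologically finitely generated and $R$-perfect.
\end{lemma}

\begin{proof}
Let $H_n$ and $G_n$ be the subgroups of elements with all coordinates in $\m^{*n}$. The map $h\mapsto h-I$ identifies $H_n/H_{n+1}$ with the additive group of trace zero matrices of the corresponding block shape over $\m^{*n}/\m^{*(n+1)}$. For $n\geq2$, $a\in\m$, $b\in\m^{*(n-1)}$ and $i\in\{2,3\}$, we have
$$[E_{i,i+1}(a),E_{i+1,i}(b)]\equiv I+ab(\varepsilon_{ii}-\varepsilon_{i+1,i+1})\pmod{\m^{*(n+1)}}.$$
Together with \eqref{steinberg}, this shows that $H_n\leq[H,H]H_{n+1}$ for all $n\geq2$. Hence $H_2\leq\overline{[H,H]}$. As $(x,x',z)=\iota_1(x,z)\,\iota_2(x',0)$, it follows that $G_2\leq\overline{[G,G]}$, and equality holds because $G/G_2$ is abelian. In particular, the Frattini subgroup of the pro-$p$ group $G$ is open. So $G$ is topologically finitely generated, and then $[G,G]$ is closed \cite[Propositions 1.14 and 1.19]{DDMS}.
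\end{proof}

\begin{proposition}\label{perfectnonlinear}
Let $\Gamma\leq G$ be the abstract subgroup generated by the elements $\iota_1E_{ij}(t)$ and $\iota_2E_{ij}(t)$, for $(i,j)\in\Delta$. Then $\Gamma$ is not linear over any commutative ring.
\end{proposition}

\begin{proof}
By \eqref{steinberg} and induction on $n$, the group $\Gamma$ contains $\iota_\nu E_{ij}(t^n)$ for all $n\geq1$, $\nu\in\{1,2\}$ and $(i,j)\in\Delta$. Hence it contains $\iota_\nu E_{ij}(a)$ for all $a\in t\F_p[t]$.

Fix $j\geq 1$, put $M=N_j$ and $N=N_{j+1}$, and write
$$f_j=e_{N_1}+\dots+e_{N_j}=\sum_{i=0}^{M-1}c_iX^{p^i},\qquad c_i\in\F_p[t].$$
For $a,b\geq1$, consider the following product of commutators of elements of $\Gamma$:
$$w(a,b)=\big[\iota_2E_{12}(t^a),\,\iota_2E_{25}(t^b)\big]\ \prod_{i=0}^{M-1}\big[\iota_1E_{12}(-c_it^{ap^i}),\,\iota_1E_{25}(t^{bp^i})\big].$$
We have $\iota_1E_{15}(z)=(\0,\0,z)$ and $\iota_2E_{15}(z)=(\0,\0,f(z))$. So \eqref{steinberg} gives
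$$w(a,b)=\big(\0,\0,(f-f_j)(t^{a+b})\big)=\Big(\0,\0,\sum_{i>j}e_{N_i}(t^{a+b})\Big).$$
By \eqref{triangular}, the last coordinate is zero if $a+b<N$, and it equals $e_N(t^N)\neq0$ if $a+b=N$. Thus, for every $j$, the group $\Gamma$ contains a ladder of height $N_{j+1}-1$ and width $N_j+1\leq4^{N_j}$. By \eqref{growth} and Lemma \ref{ladder}, $\Gamma$ is not linear over any commutative Noetherian ring.

If $\Gamma\leq\GL_n(Q)$ for an arbitrary commutative ring $Q$, then $\Gamma\leq\GL_n(Q_0)$, where $Q_0$ is the subring generated by the entries of the generators of $\Gamma$ and of their inverses. As $Q_0$ is finitely generated, it is Noetherian, a contradiction.
\end{proof}

\subsection{Groups of small dimension}

For odd $N\geq3$, put
$$B_N(X,Y)=\sum_{1\leq i<N/2}e_i(X)\,e_{N-i}(Y),$$
and let $B=\sum_{j\geq1}B_{N_j}\in R[[X,Y]]$. The series $B$ is additive in each variable, so the product
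$$(x,z)(y,w)=(x+y,\ z+w+B(x,y))$$
turns $\m\times\m$ into an $R$-standard group $U$ of dimension $2$.

\begin{proposition}\label{dimtwo}
The group $U$ is not linear over any commutative Noetherian ring.
\end{proposition}

\begin{proof}
Let $C_N(X,Y)=B_N(X,Y)-B_N(Y,X)$ and $C=\sum_{j\geq1}C_{N_j}$. In $U$ we have
$$[(x,0),(y,0)]=(0,C(x,y)).$$
As $N$ is odd, $C_N=\sum_{i=1}^{N-1}\pm\, e_i(X)e_{N-i}(Y)$. Let $a,b\geq1$. By \eqref{triangular}, the $i$-th term vanishes at $(t^a,t^b)$ unless $a\geq i$ and $b\geq N-i$. Hence
\begin{equation}\label{antidiagonal}
C_N(t^a,t^b)=\begin{cases}0&\text{if } a+b<N,\\ \pm\, e_a(t^a)e_b(t^b)\neq0&\text{if } a+b=N.\end{cases}
\end{equation}

Fix a large $j$, and put $M=N_j$, $N=N_{j+1}$ and $C'=C_{N_1}+\dots+C_{N_j}$. The polynomial $C'$ is an $R$-linear combination of monomials $X^{p^\alpha}Y^{p^\beta}$ with $0\leq\alpha,\beta<M$. Only monomials with $\alpha\neq\beta$ occur, as the others cancel in each $C_{N_i}$. In order to eliminate $C'$, we use the polynomial
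$$W(S,T)=\prod_{i=1}^{M}\big(S^{p^i}-T\big)\big(T^{p^i}-S\big)=\sum_{r,s}\lambda_{rs}S^rT^s\in\F_p[S,T].$$
It has at most $4^M$ non-zero coefficients. Its homogeneous part of highest degree is $S^DT^D$, where $D=p+\dots+p^M<2p^M$. For $\alpha\neq\beta$ as above, one of the factors of $W$ vanishes at $(t^{p^\alpha},t^{p^\beta})$, and so
$$\sum_{r,s}\lambda_{rs}\,(t^{a+r})^{p^\alpha}(t^{b+s})^{p^\beta}=t^{ap^\alpha+bp^\beta}\,W\big(t^{p^\alpha},t^{p^\beta}\big)=0.$$
Therefore $\sum_{r,s}\lambda_{rs}C'(t^{a+r},t^{b+s})=0$ for all $a,b\geq1$. It follows that
$$w(a,b)=\prod_{\lambda_{rs}\neq0}\big[(\lambda_{rs}t^{a+r},0),\,(t^{b+s},0)\big]=\Big(0,\ \sum_{i>j}\sum_{r,s}\lambda_{rs}\,C_{N_i}(t^{a+r},t^{b+s})\Big).$$

Let $h=N-2D-1$. If $a+b\leq h$, then $(a+r)+(b+s)<N$ whenever $\lambda_{rs}\neq0$, and $w(a,b)$ is trivial by \eqref{antidiagonal}. If $a+b=h+1$, then by \eqref{antidiagonal} exactly one term of the sum is non-zero, namely the one with $i=j+1$ and $r=s=D$. So $U$ contains a ladder of height $h>N_{j+1}-4p^{N_j}-1$ and width at most $4^{N_j}$. This holds for all large $j$, and the result follows from \eqref{growth} and Lemma \ref{ladder}.
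\end{proof}

\begin{proposition}\label{dimone}
Every $R$-standard group $S$ of dimension $1$ is $R$-linear.
\end{proposition}

\begin{proof}
By a theorem of Lazard \cite{La54}, a one-dimensional formal group law over a domain is commutative. So $S$ is a countably based abelian pro-$p$ group. Its $p$-th power map is given by a series in $R[[X]]$.

If this series is zero, then by Pontryagin duality $S$ is a product of countably many cyclic groups of order $p$. Hence it embeds continuously in the additive group of $\F_p[[t]]$, and so in $\GL_2(R)$.

Otherwise the series has finitely many zeros in $\m$, by Subsection \ref{notation}. Some open subgroup $S_0$ of $S$ then has no elements of order $p$, so it is torsion-free. Its Pontryagin dual is a countable divisible $p$-group, and hence $S_0$ is a product of countably many copies of $\Z_p$. Since $1+t\F_p[[t]]\cong\Z_p^{\N}$ as topological groups \cite[Chapter II, Proposition 5.7]{Neu}, $S_0$ embeds continuously in $\GL_1(R)$. The induced representation shows that $S$ is $R$-linear.
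\end{proof}

\begin{proof}[Proof of Theorem \ref{mainp}]
The group $G$ of Subsection \ref{perfect} is $R$-perfect by Lemma \ref{isperfect}. By Proposition \ref{perfectnonlinear}, it has a subgroup that is not linear over any commutative ring, which proves (i). Part (ii) is Proposition \ref{dimtwo}. Part (iii) follows from Proposition \ref{dimone} and the reduction in Subsection \ref{standard}.
\end{proof}

\end{document}
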